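\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{note}[theorem]{Note}
\numberwithin{equation}{section}

\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
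\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Per}{Per}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ur}{ur}\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\newcommand{\QQ}{\mathbf{Q}}\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Qp}{\QQ_p}\newcommand{\Zp}{\ZZ_p}
\newcommand{\TT}{\mathbf{T}}\newcommand{\HH}{\mathbf{H}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fd}{\mathfrak{d}}\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Iw}{\mathrm{Iw}}\newcommand{\Kl}{\mathrm{Kl}}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}

\title{Modular abelian surfaces of analytic rank zero, via Nakayama's lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A/\QQ$ be a modular abelian surface with $L(A,1)\ne0$ which is either generic or the Weil restriction of a non-$\QQ$-curve over an imaginary quadratic field. Loeffler and Zerbes proved that $A(\QQ)$ and the $p$-part of the Tate--Shafarevich group are finite, under hypotheses which include smoothness of the $\GSp_4$ eigenvariety at $A$. We give a simpler proof from the same geometric inputs. A non-zero Selmer class forces a linear relation, over the Hecke algebra, among the localisations of the Euler system classes; and the corresponding relation among automorphic periods contradicts $L(A,1)\ne0$. No main conjecture or theory of Kolyvagin systems is used. The argument needs no big-image hypothesis, and needs smoothness only when the two unit roots of Frobenius at $p$ coincide.
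\end{abstract}

\maketitle

\section{Introduction}

\subsection{Abelian surfaces}

According to the Birch--Swinnerton-Dyer conjecture, an abelian variety over $\QQ$ whose $L$-function is non-zero at $s=1$ should have finitely many rational points. For elliptic curves this is a theorem of Kolyvagin \cite{Kol}. Loeffler and Zerbes \cite[Theorem A]{LZ} obtained a conditional analogue for abelian surfaces, using the Euler system for $\GSp_4$. The purpose of this paper is to give a simpler proof of their theorem, in the following stronger form.

\begin{ltheorem}\label{thm:main}
Let $A/\QQ$ be an abelian surface such that:
\begin{enumerate}
\item $L(A,1)\ne0$;
\item either $\End_{\overline\QQ}(A)=\ZZ$, or $A=\Res_{K/\QQ}E$, with $K$ imaginary quadratic and $E/K$ a non-CM elliptic curve which is not $\overline\QQ$-isogenous to its conjugate;
\item $A$ is associated to a cuspidal automorphic representation $\pi$ of $\GSp_4/\QQ$;
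\item $L(A,\chi,1)\ne0$ for some odd Dirichlet character $\chi$.
\end{enumerate}
Let $p$ be an odd prime such that:
\begin{enumerate}[resume]
\item $A$ has good ordinary reduction at $p$, with unit Frobenius eigenvalues $\alpha,\beta$;
\item either $\alpha\ne\beta$, or $\pi$ is deformable at $p$ (Definition \ref{def:def}).
\end{enumerate}
Then $A(\QQ)$ and $\Sha_{p^\infty}(A/\QQ)$ are finite. In the Weil restriction case, so are $E(K)$ and $\Sha_{p^\infty}(E/K)$.
\end{ltheorem}

\begin{remark}\label{rem:hyp}
The hypotheses compare with those of \cite{LZ} as follows.
\begin{itemize}
\item Conditions (1)--(5) are the same. In \emph{op.\,cit.} $\pi$ is always assumed deformable, and the big-image conditions of \cite[\S3.5]{MR} are imposed. The latter exclude $p=2$, since $A[p]$ is self-dual. So Theorem \ref{thm:main} contains \cite[Theorem A]{LZ}.
\item Primes satisfying (5) with $\alpha\ne\beta$ exist. Ordinary primes have density one \cite{Saw}, and Frobenius has distinct eigenvalues at a set of primes of positive density, by Chebotarev's theorem and (G1) below. Hence (1)--(4) already imply that $A(\QQ)$ is finite.
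\item Both proofs use a character $\chi$ of conductor prime to $p$. For a Weil restriction, the quadratic character of $K$ will do. If $A$ is generic and the character in (4) is ramified at $p$, we replace it using \cite{RY}: a unitary cuspidal representation of $\GL_4/\QQ$ has non-vanishing central twists by infinitely many odd characters of conductor prime to any given integer. (Thus (4) is in fact automatic.) We make no other use of this result.
\end{itemize}
\end{remark}

\subsection{Outline of the argument}

The weight of $\pi$ is not cohomological, so the Euler system and its regulator formula exist at first only at nearby points of a $p$-adic family. In \cite{LZ}, deformability is used to extend the coherent cohomology class of $\pi$ to a family of eigenclasses. This leads to a $p$-adic $L$-function with a cyclotomic variable, and to a meromorphic Eichler--Shimura isomorphism. The leading-term theory of \cite{LZH} deals with the possible singularity of this isomorphism at $\pi$, and the theorem then follows by descent from one divisibility in the Iwasawa main conjecture.

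We omit all of these steps. We work over one line in weight space, with the whole Hecke algebra $\TT$ near the maximal ideal $\fm$ of $\pi$, and with the Dirichlet characters $\psi$ of $p$-power order which are \emph{locally trivial} at $p$ and at the bad primes. Each $\psi$ gives two elements of finite $\TT$-modules: the localisation $s_\psi$ at $p$ of an Euler system class, and a coherent period $\theta_\psi$. The proof consists of three assertions.
\begin{enumerate}[(I)]
\item Evaluation on the class of $\pi$ kills all multiples by elements of $\fm$, but does not kill $\theta_1$, because $L(A,1)L(A,\chi,1)\ne0$ (Proposition \ref{prop:nonzero}).
\item Any $\TT$-linear relation among the $s_\psi$ also holds among the $\theta_\psi$ (Corollary \ref{cor:transfer}). This can be checked at cohomological points. Since $\psi$ is trivial at $p$, the local constants there do not depend on $\psi$, and we need neither their values nor their interpolation.
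\item If the Selmer group of $V_pA$ is non-zero, then $s_1\in\sum_\psi\fm\,s_\psi$ locally at $\fm$ (Theorem \ref{thm:nak}). This is Nakayama's lemma, together with a Kolyvagin argument using a single auxiliary prime, which we give in full.
\end{enumerate}

No result of \cite{LZ} is quoted. The geometric inputs are Theorems \ref{thm:periods}, \ref{thm:families}, \ref{thm:ES} and \ref{thm:reg}, which come from the papers on which \cite{LZ} also rests; some of these are preprints. Like \cite{LZ}, we rely on Arthur's classification for $\GSp_4$ \cite{GT}. We do not reprove the other results of \cite{LZ}, on general weights and on the main conjecture.

\begin{remark}
The strategy of approaching $\pi$ through cohomological weights, the lines in weight space, the Eisenstein family, and the computation behind (I) are all taken from \cite{LZ}. Step (III) descends from the leading-term arguments of \cite{LZBK,LZH}. In particular, the principle that an Euler system with too strong a local condition must vanish is used there, and goes back to \cite{MR}. Proposition \ref{prop:kol} is a form of Kolyvagin's argument (cf.\ \cite{Rub}), and its local computation is in the spirit of \cite{Nek}. What is new here is to apply these ideas to a minimal module over a possibly singular Hecke algebra, and to transfer only linear relations.
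\end{remark}

\section{Setup and notation}

\subsection{Groups and weights}

Fix an isomorphism $\overline\QQ_p\cong\mathbf C$. Let $L/\Qp$ be a finite extension, with integers $\cO$, which we enlarge whenever necessary. We write $\varepsilon$ for the cyclotomic character, and $\ur(u)$ for the unramified character of $G_{\Qp}$ sending arithmetic Frobenius to $u$.

Let $G=\GSp_4$, with multiplier $\mu$, and let $H=\GL_2\times_{\GL_1}\GL_2\subset G$. Weights are pairs $\nu=(r_1,r_2)$, normalised so that the cohomological weights are those with $r_1\ge r_2\ge0$, and $\pi$ has weight $(-1,-1)$. In this paper $r_1$ and $r_2$ are always odd. Let $N$ be the conductor of $A$ and $K^p$ the paramodular group of level $N$. (Cohomology at this level means invariants at a neat normal sublevel.) Let $\mathbb T$ be the algebra generated by the spherical Hecke operators away from $pN$ and the two Iwahori-level operators $U_1,U_2$. These are normalised to have eigenvalues $\alpha'$ and $\alpha'\beta'/p^{r_2+1}$ on a $p$-stabilisation whose first two Hecke parameters are $\alpha',\beta'$.

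\subsection{The abelian surface}

We assume the hypotheses of Theorem \ref{thm:main} from now on, and put $V=V_pA\otimes L$. We use three standard facts.
\begin{enumerate}[(G1)]
\item $V$ is absolutely irreducible. The image of $G_\QQ$ contains a scalar of infinite order and, in a suitable basis, an open subgroup of $\SL_2(\Zp)\times\SL_2(\Zp)$. This follows for every $p$ from (2), by Serre's open image theorems \cite{Ser} and Faltings' isogeny theorem.
\item $H^1(\QQ_\ell,V(\psi))=0$ for $\ell\ne p$ and $\psi$ of finite order. Indeed $A$ has finite $p$-power torsion over each finite extension of $\QQ_\ell$, so $H^0$ and $H^2$ vanish.
\item There is a $G_{\Qp}$-stable plane $\cF^2V$, with constituents $\varepsilon\ur(\alpha^{-1})$ and $\varepsilon\ur(\beta^{-1})$, such that $V/\cF^2V$ is unramified with constituents $\ur(\alpha)$ and $\ur(\beta)$. None of these four characters is $1$ or $\varepsilon$.
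\end{enumerate}
Since $V$ is irreducible, $\pi$ is of general type. We take it to be the globally generic member of its packet. In the unitary normalisation it has trivial central character, and its conductor is $N$.

\begin{definition}[{\cite[\S6]{LZ}}]\label{def:def}
We call $\pi$ \emph{deformable} if the eigenvariety of \cite{BP}, of tame level $K^p$, is smooth at the point $(\pi,\alpha,\beta)$, and the weight map has non-zero differential there.
\end{definition}

\subsection{Dirichlet characters}

Fix $\chi$ as in (4), of conductor prime to $p$ (Remark \ref{rem:hyp}). By complex conjugation, $L(A,\chi^{-1},1)\ne0$ as well. Let $S$ be the set of primes dividing $N$ or the conductor of $\chi$. Fix integers $c_1,c_2>1$ prime to $6p$ and to $S$, and let $\Sigma$ consist of $S$ and the primes dividing $pc_1c_2$.

Let $\cK$ be the set of finite abelian $p$-extensions $F/\QQ$ in which every prime of $\Sigma$ splits completely. Put $\Delta_F=\Gal(F/\QQ)$, and let $\cX$ be the set of all characters of these groups. Each $\psi\in\cX$ is even, has square-free conductor, and is trivial on the decomposition groups at $\Sigma$.

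\section{Tame test data and periods}

\subsection{The two periods}

For $\psi\in\cX$, a \emph{$\psi$-datum} $\fd$ is a linear combination of triples $(g,\Phi_1,\Phi_2)$. Here $g\in G(\mathbf A_{\mathrm f}^p)$, and $\Phi_1,\Phi_2$ are Schwartz functions on $(\mathbf A_{\mathrm f}^p)^2$ on which the unit scalars act by the inverses of $\chi^{-1}\psi$ and $\chi\psi$ respectively.

Let $\eta$ be a class of tame level $K^p$ in $H^2$ of the automorphic vector bundle of weight $(r_1,-r_2-2)$ on the Siegel threefold. We call this group the \emph{coherent $H^2$ of weight $(r_1,r_2)$}. Let $\eta\otimes\psi$ be the product of $\eta$ with the locally constant function $\psi\circ\mu$. For even $j$, the \emph{period} $\Per_\fd(\eta;j)$ is obtained by restricting $g(\eta\otimes\psi)$ to $H$ and pairing it with
\[
 \mathcal E^{\Phi_1}(0,j)\boxtimes\mathcal E^{\Phi_2}(r_1-r_2-j,0).
\]
Here $\mathcal E^\Phi(a,b)$ is the $p$-depleted Eisenstein series of weight $a+b+1$ of \cite[\S7]{LPSZ}. Both factors are depletions of ordinary families, and so are overconvergent. The construction has a version $\Per^{\Iw}$ at Iwahori level at $p$, and a version $\Per^{\Kl}$ at Klingen level. We write $M(\nu)$ for the ordinary part of the higher Coleman theory group $H^2_{w_1,\mathrm{an}}(K^p,\nu,\mathrm{cusp})^{-,\mathrm{fs}}$ of \cite{BP}.

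\begin{theorem}\label{thm:periods}\
\begin{enumerate}[(a)]
\item \textup{\cite[\S4 and Theorem 9.2.1]{LZG}} Over an affinoid family of parameters $(r_1,r_2,j)$, the period $\Per^{\Iw}_\fd$ is a linear form on $M(\nu)$, compatible with base change. For integers $0\le j\le r_1-r_2$ it is compatible with the classical cup product.
\item \textup{\cite[\S\S3--4]{LPSZ}} Fix $r_2\ge1$. The Klingen-ordinary parts of the classical coherent $H^2$, for $r_1\ge r_2+3$, are fibres of a finite projective Hecke module over the Iwasawa algebra in $r_1$ (the dual of the $H^1$ studied there). The period $\Per^{\Kl}_\fd$ is a linear form on this module, analytic in $j$.
\item \textup{\cite[\S\S8--10]{LPSZ}, \cite[\S5]{Loe}} Let $\Pi$ be generic, cuspidal, of general type and conductor $N$, with $r_2\ge1$. Let $\eta$ be its ordinary eigenclass at Iwahori or Klingen level. For $0\le j\le r_1-r_2$, the corresponding period is
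\[
 c(\eta)\,E_p(\Pi,j)\,Z_\fd(\Pi,j)\,
 \Lambda\big(\Pi\otimes\psi,\tfrac{1-r_1+r_2}2+j\big)\,
 \Lambda\big(\Pi\otimes\chi^{-1},\tfrac{1+r_1-r_2}2\big).
\]
Here $c(\eta)\ne0$ depends only on $\eta$, and the other factors are the same at both levels.
\end{enumerate}
\end{theorem}

The factor $Z_\fd$ is the product of the normalised local zeta integrals away from $p\infty$. For $\psi=1$ and any given $\Pi$ and $j$, it is non-zero for some $\fd$ which is spherical outside $S$ \cite[Theorem 8.8]{LPSZ}. The factor $E_p$ is a product of terms $1-\zeta p^a\lambda^{\pm1}$, with $\zeta$ a root of unity, $a\in\ZZ$, and $\lambda$ a Hecke parameter. Such terms are non-zero, since $|\lambda|=p^{(r_1+r_2+3)/2}$ and $r_1+r_2$ is even.

\subsection{The period of $A$}

\begin{proposition}\label{prop:nonzero}
There are a $\mathbb T$-eigenvector $\eta_0\in M(-1,-1)$ with the eigenvalues of $(\pi,\alpha,\beta)$, and a $1$-datum $\fd_1$ spherical outside $S$, such that $\Per^{\Iw}_{\fd_1}(\eta_0;0)\ne0$.
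\end{proposition}

\begin{proof}
Take the vector of $\pi$ which is new away from $p$ and is the Iwahori eigenvector for $(\alpha,\beta)$ at $p$. It defines an ordinary class $\eta^{\mathrm{cl}}$ in the classical cuspidal coherent $H^2$. By the sharp slope bounds of Boxer--Pilloni \cite{BP2} (see \cite[\S4.10]{BCGP} for this weight), the two largest Bruhat cells $w_2,w_3$ have no ordinary cohomology, and the ordinary cohomology of $w_1$ is the same for algebraic and locally analytic coefficients. So $\eta^{\mathrm{cl}}$ lifts uniquely to an ordinary eigenclass with support over the closure of the cell $w_1$. Let $\eta_0$ be the image of this lift in $M(-1,-1)$.

By Theorem \ref{thm:periods}(a), the period of $\eta_0$ at $j=0$ is the cup product of $\eta^{\mathrm{cl}}$ with two classical Eisenstein series of weight one. Up to a non-zero constant, this is the integral over $H$ of the corresponding automorphic forms \cite{Har}. That integral unfolds to a product of local zeta integrals \cite[\S9]{LPSZ}. The computations at finite places do not depend on $\pi_\infty$, and contribute
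\[
 E_p(\pi,0)\,Z_{\fd_1}(\pi,0)\,L(A,1)\,L(A,\chi^{-1},1).
\]
This is non-zero for a suitable $\fd_1$. The archimedean integral is evaluated in \cite[\S8]{LPSZ} from Moriyama's formula \cite{Mor}, which covers generic limits of discrete series as well. It is a non-zero multiple of a product of $\Gamma$-factors.
\end{proof}

\section{Families of cohomology classes}

\subsection{One-parameter families}

Let $U$ be a small affinoid disc around $0$ in the space of characters of $\Zp^\times$, with coordinate $k$. Its ring of functions $R$ is a principal ideal domain. We fix an integer $n\ge2$ and put
\[
 (r_1,r_2,j)=(nk-1,\ k-1,\ -k).
\]
If $\alpha=\beta$, we choose $n$ so that the preimage of this line in the eigenvariety is smooth at $\pi$. By deformability, this excludes at most one value of $n$. The integers $k_i=(p-1)p^i$ tend to $0$ in $U$.

\begin{theorem}\label{thm:families}
For $U$ small enough, the following hold.
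\begin{enumerate}[(a)]
\item \textup{\cite[\S\S5--6]{BP}; see \cite[\S3]{LZG}.} The $R$-module $M=M(nk-1,k-1)$ is finite, and its fibres are the spaces $M(\nu)$, since $2$ is the top degree of the cuspidal complex. In sufficiently regular weight, that complex computes the ordinary classical cuspidal cohomology.
\item \textup{\cite[\S2]{LRZ}} The ordinary \'etale $H^3$ of the Iwahori tower gives a finite $R$-module $\HH$ with commuting actions of $\mathbb T$ and $G_\QQ$. Every eigensystem in its fibre at $k_i$ occurs in classical \'etale cohomology. If it occurs there only in degree $3$, the two generalised eigenspaces agree.
\end{enumerate}
\end{theorem}

Put $M^\vee=\Hom_R(M,R)$. Each datum gives an element $\theta(\fd)=\Per^{\Iw}_\fd(-;-k)$ of $M^\vee$. Specialising at $k=0$ and evaluating on $\eta_0$ gives a map $\ev:M^\vee\to L$, which is non-zero by Proposition \ref{prop:nonzero}.

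Replace $\HH$ by its torsion-free quotient, and let $\TT$ be the image of $R\otimes\mathbb T$ in $\End_R(M^\vee\oplus\HH)$. Since $\eta_0$ is an eigenvector, it determines a maximal ideal $\fm$ of $\TT$, and
\begin{equation}\label{eq:ev}
 \ev:M^\vee\to\TT/\fm=L\ \text{ is $\TT$-linear},\qquad \ev(\theta(\fd_1))\ne0.
\end{equation}
After shrinking $U$, there is a direct factor of $\TT$ in which $\fm$ is the only point above $k=0$. We project everything to this factor and keep the same notation. Any element of $\TT\smallsetminus\fm$ can now be made a unit by shrinking $U$ further.

\subsection{Good points}

Call an eigensystem $x$ of weight $(r_1,r_2)$, with $r_2\ge1$ and $r_1-r_2\ge3$, \emph{good} if it is the ordinary $p$-stabilisation of a generic cuspidal representation $\Pi_x$ of general type and of conductor exactly $N$. Let $V_x$ be the dual of the spin Galois representation of $\Pi_x$. We normalise $\HH$ so that $V_x$ is the representation occurring in it. By multiplicity one \cite{GT} and newvector theory \cite{RS}, the generalised eigenspace of a good $x$ is a line in coherent $H^2$, is a copy of $V_x$ in \'etale $H^3$, and vanishes in other degrees (cf.\ \cite[\S2]{LZG}).

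\begin{lemma}\label{lem:good}
For $i\gg0$, every point of $\TT$ above $k_i$ is good.
\end{lemma}

\begin{proof}
These points are classical and Zariski-dense, so their Galois representations give a continuous pseudo-character with values in $\TT^{\mathrm{red}}$. They converge to $\fm$ as $i\to\infty$. Since $V$ is absolutely irreducible, so are their Galois representations for $i\gg0$, and these converge to $V$ in suitable bases. Eisenstein, CAP and Yoshida eigensystems have reducible Galois representations, so our points come from cuspidal representations $\Pi$ of general type.

The Hecke parameters of $\Pi_p$ have valuations $0$, $r_2+1$, $r_1+2$ and $r_1+r_2+3$. No two of these differ by $1$, so $\Pi_p$ is an irreducible unramified principal series. Since $\Pi$ has $K^p$-fixed vectors, it is generic at the primes dividing $N$, and its conductor $N'$ divides $N$ \cite{RS}. On the other hand, Artin conductors can only drop in a limit: the action of wild inertia is eventually constant, and the inertia invariants can only grow. So $N\mid N'$ for $i\gg0$, by local-global compatibility \cite{Mok}.
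\end{proof}

From now on, ``good point'' means one of these points. For $i\gg0$, the fibres of $M^\vee$ and $\HH$ at $k_i$ are the direct sums of their specialisations at good points, and each good point occurs in both. Hence $\TT$ is reduced and acts faithfully on each module, and we have the following \emph{density principle}: an element of $\TT$, $M^\vee$ or $\HH$ which vanishes at almost all good points is zero.

If $\alpha=\beta$, then $\TT$ is a one-dimensional quotient of the ring of the smooth curve chosen above. So in this case we may assume that $\TT$ is a principal ideal domain.

\subsection{Ordinary filtrations at $p$}

Define characters $G_{\Qp}\to\TT^\times$ by
\[
 \xi_0=\ur(U_1),\qquad \xi_1=\ur(U_2/U_1)\,\varepsilon^{k},\qquad
 \xi_2=\varepsilon^{1+(n+1)k}\xi_1^{-1},\qquad \xi_3=\varepsilon^{1+(n+1)k}\xi_0^{-1}.
\]
By \cite{Urb}, each $V_x$ has a decreasing $G_{\Qp}$-stable flag $\cF^\bullet V_x$ with $\cF^a/\cF^{a+1}=\xi_a(x)$.

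\begin{proposition}\label{prop:rho}
After shrinking $U$, we have $\HH=\rho\otimes_\TT\cN$, where $\cN$ is a finite $\TT$-module and $\rho$ is a free rank $4$ representation of $G_\QQ$ over $\TT$ with $\rho/\fm\rho=V$. Moreover, $\rho$ has a $G_{\Qp}$-stable flag $\cF^\bullet\rho$ with graded pieces $\TT(\xi_a)$, which specialises to $\cF^\bullet V_x$ at good points.
\end{proposition}

\begin{proof}
By density, the image of $\TT[G_\QQ]$ in $\End(\HH)$ satisfies the Cayley--Hamilton identity for our pseudo-character. Rigid-analytic local rings are henselian and $V$ is absolutely irreducible. So this image is $M_4(\TT)$ for small $U$ \cite[Theorem 2.22]{Che}, which gives the first claim.

If $\alpha\ne\beta$, choose $g\in G_{\Qp}$ such that the $\xi_a(g)$ are distinct modulo $\fm$, and make their differences units. If $\alpha=\beta$, choose $g$ in inertia with $\varepsilon(g)$ of infinite order. In both cases the $\xi_a(g)$ are distinct at every good point. Put
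\[ \cF^a\rho=\ker\prod_{b\ge a}(g-\xi_b(g)). \]
This is a direct summand of rank $4-a$: in the first case it is a sum of eigenspaces, and in the second it is a saturated submodule over a principal ideal domain. Its fibre at a good point is $\cF^aV_x$. The remaining claims follow by density.
\end{proof}

This is our only use of hypothesis (6). The reduction of $\cF^2\rho$ modulo $\fm$ is the plane $\cF^2V$ of (G3), and we write $\cF^1V$ for the reduction of $\cF^1\rho$.

The complexes $R\Gamma(\Qp,\TT(\xi_a))$ are perfect and commute with base change \cite[\S1]{Pot}. By (G3), their fibres at $\fm$ have one-dimensional cohomology, in degree $1$. So we may assume that they are isomorphic to $\TT[-1]$. Then, naturally in the finite $\TT$-module $Y$,
\begin{equation}\label{eq:local}
 H^0(\Qp,Y(\xi_a))=0,\qquad H^1(\Qp,Y(\xi_a))\cong Y .
\end{equation}

\subsection{Comparison of the periods}

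The regulator formula involves $\Per^{\Kl}$ at $j=-k$, which is outside the range of Theorem \ref{thm:periods}(c). We therefore extend the comparison by continuity. (A related comparison is obtained by another method in \cite{GR}.)

\begin{proposition}\label{prop:compare}
Let $x$ be a good point, with eigenclasses $\eta_x^{\Iw}$ and $\eta_x^{\Kl}$. There is a constant $b_x$ such that $\Per_\fd^{\Iw}(\eta_x^{\Iw};j)=b_x\Per_\fd^{\Kl}(\eta_x^{\Kl};j)$ for all $j\in U$, all $\psi\in\cX$ and all $\psi$-data $\fd$.
\end{proposition}

\begin{proof}
Let $x$ have weight $(r_1,r_2)$. Keep $r_2$ fixed and let the first weight $r$ vary in a small disc $D$ around $r_1$. In both theories $x$ occurs once, and in one degree. So both eigenclasses extend to rank one families over $D$. Write $I_\fd(r,j)$ and $J_\fd(r,j)$ for the Iwahori and Klingen periods of these families; they are analytic on $D\times U$.

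Take $r=r_1+k_i$ with $i\gg0$. The member of the Iwahori family at $r$ is good, by the proof of Lemma \ref{lem:good}. It is Klingen-ordinary and its eigenvalues tend to those of $x$, so it is also the member of the Klingen family at $r$.

Choose a $1$-datum $\fd'$ with $J_{\fd'}(r_1,0)\ne0$. This is possible since $r_1-r_2\ge3$: the two $L$-values in Theorem \ref{thm:periods}(c) are then non-zero, by absolute convergence and the functional equation. The same theorem gives
\[
 I_\fd(r,j)\,J_{\fd'}(r,0)=J_\fd(r,j)\,I_{\fd'}(r,0)
\]
for $r$ as above and all integers $j\in U$ with $0\le j\le r-r_2$. These pairs are Zariski-dense in $D\times U$, so the identity holds everywhere. Now put $r=r_1$.
\end{proof}

\section{The explicit reciprocity law}

\subsection{Euler systems}

By (G1) we can fix $g_0\in G_{\QQ^{\mathrm{ab}}}$ with $g_0-1$ invertible on $V$, and hence, after shrinking $U$, on $\rho$. Let $Y$ be a finite $\TT$-module. For $F\in\cK$, let $G_\QQ$ act diagonally on $(\rho\otimes Y)[\Delta_F]$. By Shapiro's lemma, its $H^1$ is $H^1(F,\rho\otimes Y)$. Since $g_0-1$ is invertible, each class contains exactly one cocycle vanishing at $g_0$. We always identify a class with this cocycle.

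\begin{definition}
An \emph{Euler system with coefficients in $Y$} is a family of classes $z_F\in H^1(\QQ,(\rho\otimes Y)[\Delta_F])$, for $F\in\cK$, unramified outside $\Sigma$ and the conductor of $F$, such that:
\begin{enumerate}[(i)]
\item the coefficients of all values of all the $z_F$ lie in one bounded subset of $\rho\otimes Y$;
\item for $F\subset F'$, the image of $z_{F'}$ is $\prod_\ell\det\big(1-\ell^{-1}\mathrm{Frob}_\ell\mid\rho[\Delta_F]\big)\cdot z_F$, where $\ell$ runs over the primes ramified in $F'$ but not in $F$, and the determinant is over $\TT[\Delta_F]$;
\item the image of $z_F$ in $H^1(\Qp,(\rho/\cF^1\rho)\otimes Y)[\Delta_F]$ is zero.
\end{enumerate}
\end{definition}

For $\psi\in\cX$, let $z_\psi$ be the image of $z_F$ under $\psi$, where $F$ is the field cut out by $\psi$. Recall that $\psi$ is trivial on $G_{\Qp}$. By (iii) and \eqref{eq:local}, the image of $z_\psi$ in $H^1(\Qp,(\rho/\cF^2\rho)\otimes Y)$ comes from a unique element
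\[ s_\psi\in H^1(\Qp,Y(\xi_1))=Y, \]
after adjoining the values of $\psi$ to $L$. All of this is functorial in $Y$.

\subsection{Euler system classes}

For a good point $x$ and a $\psi$-datum $\fd$, let $\mathcal{LE}_\fd(x)\in H^1(\QQ,V_x(\psi))$ be the class of \cite{LSZ} for $\Pi_x\otimes\psi$, with parameters $(q,r)=(0,r_1-r_2)$, with tame test data $\fd$, and with the ordinary Iwahori-level test data of \cite{LRZ} at $p$.

\begin{theorem}[{\cite{LSZ}, \cite{LRZ}}]\label{thm:ES}
There are classes $z_F\in H^1(\QQ,\HH[\Delta_F])$ for $F\in\cK$, unramified outside $\Sigma$ and the conductor of $F$, and all coming from one compact Galois-stable subgroup of $\HH$. There are also $\psi$-data $\fd_\psi$ for $\psi\in\cX$, with $\fd_1$ as in Proposition \ref{prop:nonzero}. For almost all good $x$, the $z_F(x)$ satisfy the norm relations \textup{(ii)}, and $z_\psi(x)$ equals $\mathcal{LE}_{\fd_\psi}(x)$ up to a non-zero factor depending only on $x$.
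\end{theorem}

\begin{note}
This is the family of \cite[\S7.1]{LRZ}, restricted to our line and corestricted to the fields in $\cK$. Three points in the translation deserve comment.
\begin{enumerate}[(a)]
\item The classes are constructed in absolute \'etale $H^4$. To pass to $H^1$ of $\HH$, multiply them by a fixed Hecke operator which kills the geometric ordinary $H^4$. Good points are outside the support of that module. So by prime avoidance the operator can be chosen non-zero at almost all of them.
\item At $\ell$ dividing the conductor of $\psi$, the test data of \cite[\S8.4]{LSZ} are independent of the weight. They are combinations of triples $(u,\phi,\phi)$, where $u$ is a unipotent element commuting with all $\diag(a,b,a,b)$, and $\phi$ is the indicator function of $(0,1)+\ell^2\ZZ_\ell^2$. For $a,b\in\ZZ_\ell^\times$, this diagonal element of $H$ multiplies $\eta\otimes\psi$ by $\psi(ab)$, and acts on the two copies of $\phi$ as the scalars $b$ and $a$ do. By $H$-invariance we may average over $a,b$, and the result is a $\psi$-datum.
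\item The smoothing factors attached to $c_1,c_2$ are non-zero. They do not depend on $\psi$, since $\psi(c_1)=\psi(c_2)=1$.
\end{enumerate}
\end{note}

\subsection{Linear relations}

\begin{theorem}[{\cite[Theorem A]{LZBK}, \cite[Theorem A]{LZU}}]\label{thm:reg}
Let $x$ be a good point. The classes $\mathcal{LE}_\fd(x)$ are crystalline at $p$. There is a vector $\omega_x\in\mathbf D_{\mathrm{cris}}\big((V_x/\cF^2V_x)^*\big)$ such that, for all $\psi\in\cX$ and all $\psi$-data $\fd$,
\[
 \big\langle\omega_x,\ \log_{\mathrm{BK}}\mathcal{LE}_\fd(x)\big\rangle
 =a_x\,e_\psi\,\Per^{\Kl}_\fd(\eta_x^{\Kl};-1-r_2),
\]
where $a_x\ne0$ depends only on $x$, and $e_\psi\ne0$ depends only on $\psi$.
\end{theorem}

The first reference proves this formula for a canonical class attached to $\Pi_x\otimes\psi$, with the $p$-adic $L$-function of \cite{LPSZ} on the right. By the second reference and \cite[\S10]{LPSZ}, passing to the tame data $\fd$ multiplies both sides by the same zeta integrals. The constant $a_x$ collects the non-zero factor in that formula and the zeta integral of the data at $p$, which is a product of non-zero Euler factors \cite{LZU,Loe}. These depend only on the weight and the local components at $p$, which twisting by $\psi$ does not change. The constant $e_\psi$ allows for the Gauss sums used to normalise twists.

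By the density principle, applied to values of cocycles and to \eqref{eq:local}, the classes of Theorem \ref{thm:ES} satisfy (ii) and (iii). For (iii) we use that a crystalline class maps to $H^1_{\mathrm f}(\Qp,\xi_0(x))=0$. So they form an Euler system with coefficients in $\cN$, and we obtain elements $s_\psi\in\cN$. Put $\theta_\psi=e_\psi\,\theta(\fd_\psi)\in M^\vee$.

\begin{corollary}\label{cor:transfer}
If a finite sum $\sum_\psi t_\psi s_\psi$ with $t_\psi\in\TT$ is zero, then $\sum_\psi t_\psi\theta_\psi=0$.
\end{corollary}

\begin{proof}
The left side in Theorem \ref{thm:reg} depends only on the image of the class in $H^1(\Qp,V_x/\cF^2V_x)$, and $-1-r_2=-k$ on our line. Combining this with Theorem \ref{thm:ES} and Proposition \ref{prop:compare}, we find for almost every good $x$ a single linear map which sends $s_\psi(x)$ to $\theta_\psi(x)$ for all $\psi$. So $\sum t_\psi\theta_\psi$ vanishes at almost all good points, and is therefore zero.
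\end{proof}

\section{The Nakayama argument}

\subsection{Euler systems for $V$}

Let $\psi\in\cX$ and $W=V(\psi)$, and put $W'=W^*(1)\cong V(\psi^{-1})$. For $a\in\{1,2\}$ define
\[ \Sel^a(W)=\ker\big(H^1(\QQ,W)\to H^1(\Qp,W/\cF^aW)\big). \]
Let $\Sel^a(W)^\perp\subset H^1(\QQ,W')$ be the dual Selmer group, defined in the same way using the annihilator of $\cF^aW$. By (G3) the local condition at $p$ has dimension $4-a$, and complex conjugation fixes a plane in $W$. So (G2) and Poitou--Tate duality give
\begin{equation}\label{eq:PT}
 \dim\Sel^a(W)-\dim\Sel^a(W)^\perp=2-a .
\end{equation}

\begin{proposition}\label{prop:kol}
Let $z$ be an Euler system with coefficients in $\TT/\fm$, such that $z_{\psi'}\in\Sel^a(V(\psi'))$ for all $\psi'\in\cX$. If $z_\psi\ne0$, then $\Sel^a(V(\psi))^\perp=0$.
\end{proposition}

\begin{proof}
Put $c=z_\psi$, and suppose that $y$ is a cocycle representing a non-zero class in $\Sel^a(W)^\perp$. By (i), the whole Euler system takes values in one stable lattice of $V$; let $T\subset W$ be its twist. Scale $y$ to take values in $T'=T^*(1)$, and fix a basis of $\Zp(1)$. Let $\Sigma'$ consist of $\Sigma$ and the primes where $\psi$ ramifies. Let $\Omega$ be the field generated by the field of $\psi$, by $\mu_{p^\infty}$, and by the $p$-power roots of the primes in $\Sigma'$. We first prove that
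\begin{equation}\label{eq:int}
 \big\langle(\gamma-1)^{-1}c(\gamma),\,y(\gamma)\big\rangle\in\cO
 \quad\text{for all $\gamma\in G_\Omega$ with } d:=\det(\gamma-1\mid W)\ne0.
\end{equation}

\emph{Step 1: the derivative class.} Choose $m\ge1$ with $d^2\mid p^m$. Choose a prime $\ell\notin\Sigma'$ with a Frobenius element $\varphi$ close to $\gamma$ in $G_{\QQ,\Sigma'}$. By Chebotarev's theorem and continuity, it suffices to prove \eqref{eq:int} with $\varphi$ in place of $\gamma$. We may assume that $\ell\equiv1\bmod p^m$, that each prime in $\Sigma'$ is a $p^m$-th power modulo $\ell$, and that $\det(\varphi-1\mid W)$ and $d_\ell=\det(1-\ell^{-1}\varphi\mid W)$ both have the same valuation as $d$.

The subfield of $\QQ(\mu_\ell)$ of degree $p^m$ is then split at $\Sigma'$, and in particular lies in $\cK$. Let $\Delta=\langle\sigma\rangle$ be its Galois group. Applying $\psi$ to the class over its compositum with the field of $\psi$ gives a cocycle
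\[
 \tilde c=\sum_{i=0}^{p^m-1}\tilde c_i\,\sigma^i:\ G_\QQ\to T[\Delta],
 \qquad\text{with}\quad \sum_i\tilde c_i=d_\ell\,c .
\]
Map $\cO[\Delta]$ to $\cO[X]/(d,X^2)$ by $\sigma\mapsto1+X$. The image of $\tilde c$ is $X\kappa$, where $\kappa=\sum i\,\tilde c_i\bmod d$. Hence $\kappa$ is a cocycle with values in $T/dT$.

\emph{Step 2: its ramification at $\ell$.} Let $u$ be an element of inertia at $\ell$ mapping to $\sigma$, and adjust $\varphi$ by inertia so that it is trivial in $\Delta$. By (G2) there is $v\in W[\Delta]$ with $\tilde c(g)=(g-1)v$ for all $g\in G_{\QQ_\ell}$. Since $\tilde c(u)=(\sigma-1)v$ is integral, we can write
\[ v=v_0+w\sum_i\sigma^i,\qquad v_0\in T[\Delta],\quad w\in W. \]
Since $\tilde c(\varphi)$ is integral, $(\varphi-1)w\in T$. Thus $dw\in T$, and so $p^mw\in dT$. Let $\bar v_0\in T$ be the augmentation of $v_0$. The augmentation of $\tilde c(\varphi)=(\varphi-1)v$ reads
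\[ d_\ell\,c(\varphi)=(\varphi-1)(\bar v_0+p^mw), \]
while $\tilde c(u)=(\sigma-1)v_0$ maps to $X\bar v_0$. Therefore
\[ \kappa(u)\equiv d_\ell\,(\varphi-1)^{-1}c(\varphi)\pmod{dT}. \]

\emph{Step 3: global duality.} The local Tate pairings of $\kappa$ and $y$ sum to zero in $\cO/d$. At primes outside $\Sigma'\cup\{\ell\}$ both classes are unramified, and the infinite place contributes nothing since $p$ is odd. At a prime in $\Sigma'$, the decomposition group is trivial in $\Delta$, so each $\tilde c_i$ restricts to a cocycle with values in $T$. Its pairing with $y$ lies in $\cO$ and can be computed after inverting $p$. It is then zero: away from $p$ by (G2), and at $p$ because the local conditions are orthogonal.

So the pairing at $\ell$ vanishes too. As $y$ is unramified at $\ell$, this pairing is a unit times $\langle\kappa(u),y(\varphi)\rangle$. With Step 2, this proves \eqref{eq:int}.

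\emph{Step 4: a limit.} The extension $\Omega/\QQ$ is solvable, so the image of $G_\Omega$ still contains an open subgroup of $\SL_2(\Zp)^2$. Choose $\tau\in G_\Omega$ whose image is non-trivial unipotent in the first factor and non-trivial diagonal in the second. Then $\tau-1$ has rank $3$ on $W$, and $\tau$ is a limit of elements $\gamma$ as in \eqref{eq:int}. Multiplying \eqref{eq:int} by $d$ and letting $\gamma\to\tau$ gives
\[ \langle\adj(\tau-1)\,c(\tau),\,y(\tau)\rangle=0. \]
The adjugate has rank one, so this says $f(c(\tau))\,f'(y(\tau))=0$, where $f$ and $f'$ are non-zero linear forms depending only on the image of $\tau$. Let $\Gamma$ be the kernel of $G_\Omega$ on $V$. Replacing $\tau$ by $h\tau$, we obtain
\begin{equation}\label{eq:quad}
 \big(f(c(h))+f(c(\tau))\big)\big(f'(y(h))+f'(y(\tau))\big)=0\qquad\text{for all }h\in\Gamma.
\end{equation}

We claim that $c(\Gamma)$ spans $W$. Its span is $G_\QQ$-stable, so it is enough to see that it is non-zero. Let $\Gamma_0\supset\Gamma$ be the kernel of $G_\QQ$ on $V\oplus\psi$. By (G1), a central element of $G_\QQ/\Gamma_0$ acts on $W$ by a scalar other than $1$. Hence $H^1(G_\QQ/\Gamma_0,W)=0$, and so $c(\Gamma_0)$ spans $W$. By Kummer theory, $\Gamma_0/\Gamma$ embeds in a sum of copies of $\Zp(1)$. If $c(\Gamma)$ were zero, $G_\QQ$ would therefore act on $W$ through $\varepsilon$, which is absurd. In the same way, $y(\Gamma)$ spans $W'$.

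Thus $f\circ c$ and $f'\circ y$ are non-zero homomorphisms $\Gamma\to L$. A group is not the union of two proper subgroups, so both are non-zero at some $h$. Applying \eqref{eq:quad} to the powers of $h$ gives a quadratic polynomial which vanishes on $\ZZ$. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:field}
Let $z$ be an Euler system with coefficients in $\TT/\fm$.
\begin{enumerate}[(a)]
\item If $s_\psi=0$ for all $\psi\in\cX$, then $z=0$.
\item If $s_1\ne0$, then $\Sel^2(V)=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Every $z_\psi$ lies in $\Sel^2(V(\psi))$. If some $z_\psi$ were non-zero, this group would vanish by Proposition \ref{prop:kol} and \eqref{eq:PT}, which is absurd. So all $z_\psi$ are zero. By (ii), the image of $z_F$ under any character $\psi$ of $\Delta_F$ is a multiple of $z_\psi$. Hence $z_F=0$.

(b) By Proposition \ref{prop:kol} and \eqref{eq:PT} with $a=1$, the space $\Sel^1(V)$ is the line spanned by $z_1$. Its subspace $\Sel^2(V)$ does not contain $z_1$.
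\end{proof}

\subsection{The minimal module}

\begin{theorem}\label{thm:nak}
Let $z$ be an Euler system with coefficients in any finite $\TT$-module $Y$. If $\Sel^2(V)\ne0$, then after enlarging $L$ there is a finite relation
\[ t\,s_1=\sum_\psi t_\psi s_\psi,\qquad t\in\TT\smallsetminus\fm,\quad t_\psi\in\fm. \]
\end{theorem}

\begin{proof}
Fix a basis of $\rho$, and let $Y'\subset Y$ be the submodule generated by the coordinates of all values of all the cocycles $z_F$. It is finite and closed. The $z_F$ form an Euler system with coefficients in $Y'$, with the same elements $s_\psi$. Indeed (i) and (ii) are statements about the cocycles themselves, and by \eqref{eq:local} the local cohomology for $Y'$ injects into that for $Y$. So we may assume that $Y=Y'$. This property is preserved when $L$ is enlarged.

Let $\lambda:Y\to\TT/\fm$ be a non-zero $\TT$-linear map. Then $\lambda(z)$ is an Euler system with coefficients in $\TT/\fm$, and it is non-zero since $Y=Y'$. By Corollary \ref{cor:field}(a), $\lambda(s_\psi)\ne0$ for some $\psi$. By Corollary \ref{cor:field}(b), $\lambda(s_1)=0$.

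This holds for every $\lambda$, over every finite extension of $L$. So finitely many of the $s_\psi$ span $Y/\fm Y$, while $s_1\in\fm Y$. By Nakayama's lemma those $s_\psi$ generate $Y_\fm$. Hence $s_1\in\sum\fm\TT_\fm\,s_\psi$, and it remains to clear denominators.
\end{proof}

\subsection{Application to the Birch--Swinnerton-Dyer conjecture}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\Sel^2(V)\ne0$. Apply Theorem \ref{thm:nak} to the Euler system of Theorem \ref{thm:ES}. By Corollary \ref{cor:transfer}, the resulting relation gives
\[ t\,\theta_1=\sum_\psi t_\psi\theta_\psi\in\fm M^\vee,\qquad t\notin\fm. \]
Applying $\ev$, we find that $\ev(\theta_1)=0$. This contradicts \eqref{eq:ev}.

So $\Sel^2(V)=0$. Since $H^1_{\mathrm f}(\Qp,V/\cF^2V)=0$ by (G3), the Bloch--Kato group $H^1_{\mathrm f}(\QQ,V)$ is contained in $\Sel^2(V)$, and so vanishes. Its dimension is the corank of the $p^\infty$-Selmer group of $A$, which is therefore finite. Hence $A(\QQ)$ and $\Sha_{p^\infty}(A/\QQ)$ are finite. For $A=\Res_{K/\QQ}E$, these groups are $E(K)$ and $\Sha_{p^\infty}(E/K)$.
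\end{proof}

\end{document}
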